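\documentclass[12pt]{amsart}

\usepackage[totalwidth=15.75cm,totalheight=22.275cm]{geometry}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\Ann}{\mathbb A}
\newcommand{\Ut}{\tilde U}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\len}{length}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Combing the boundaries of Baker domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
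\subjclass[2020]{Primary 37F10, Secondary 30D05, 30D40}

\begin{abstract}
Let $U$ be a Baker domain of a transcendental entire function $f$. We show
that the boundary of $U$ contains points that tend to infinity under
iteration; in fact, these points form a set of Hausdorff dimension at least
one. This answers a question of Rippon and Stallard. No assumption is made on
the growth of $f$, on its singular values, or on the type or degree of $f|_U$.

We obtain the same conclusion for every immediate attracting or parabolic
basin that contains a curve to infinity whose image is relatively compact in
the basin.

The proof replaces the hairs of a Cantor bouquet by the limit set of an
invariant comb of curves in the Fatou set.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A transcendental entire function $f$ divides the plane into the \emph{Fatou
set} $F(f)$, where the iterates $f^n$ form a normal family, and its
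complement, the \emph{Julia set} $J(f)$. Much of our understanding of the
topology of $J(f)$ comes from the \emph{escaping set}
\[ I(f):=\{z\in\C: f^n(z)\to\infty\}, \]
which always meets $J(f)$ by a theorem of Eremenko \cite{E}.

The best understood case is that of a hyperbolic function of finite order with
connected Fatou set. Here $F(f)$ is a single unbounded attracting basin.
Building on \cite{AO,B,RRRS}, Bara\'nski, Jarque and Rempe \cite{BJR} proved
that its boundary is a \emph{Cantor bouquet}. In particular, the boundary is a
union of disjoint arcs to infinity, called \emph{hairs}, on which every point
except possibly the endpoint escapes. These results depend on expansion near
infinity, which is available in the \emph{Eremenko--Lyubich class} $\B$ of
functions with a bounded set of singular values.

What remains of this picture for an unbounded Fatou component of an arbitrary
entire function? Hairs need not exist, even in the class $\B$ \cite{RRRS}. So
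the first question is whether the boundary contains any escaping points at
all. It is most pressing for the following components, which never occur in
the class $\B$ \cite{EL}.

\begin{defn}[Baker domains]
A periodic component $U$ of $F(f)$ is a \emph{Baker domain} if
$U\subset I(f)$. It is called \emph{univalent} if the first return map $g$ is
injective on $U$, and \emph{doubly parabolic} if the hyperbolic distance in
$U$ between $g^n(z)$ and $g^{n+1}(z)$ tends to zero.
\end{defn}

The classical example is Fatou's function $z\mapsto z+1+e^{-z}$, whose Baker
domain is again bounded by a Cantor bouquet; see \cite[Sections 2.2 and 6]{BR}
for this and for further background.

Rippon and Stallard \cite{RS1} proved that almost every boundary point of an
escaping \emph{wandering} domain escapes, with respect to harmonic measure.
They asked whether the boundary of a Baker domain must contain at least one
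escaping point. The principal known results are the following.

\begin{thm}[{\cite{RS2,BFJK}}]\label{thm:known}
Let $U$ be an invariant Baker domain of a transcendental entire function $f$.
\begin{enumerate}
\item If $U$ is univalent or, more generally, if $f$ has finite degree on $U$
and $U$ is not doubly parabolic, then $\partial U\cap I(f)$ has full harmonic
measure.
\item If $f$ has finite degree on $U$ and $U$ is doubly parabolic, then
$\partial U\cap I(f)$ has harmonic measure zero.
\end{enumerate}
\end{thm}

The second statement shows that the harmonic measure of $U$ cannot settle the
question. For $z\mapsto z+e^{-z}$, which has a doubly parabolic Baker domain
of degree two, Fagella and Jov\'e \cite{FJ} showed that escaping boundary
points exist, but that none of them is accessible from $U$. They also found
escaping boundary points for other unbounded Fatou components, under
hypotheses on the postsingular set \cite{JF}. To our knowledge, the general
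question has remained open even in degree two. We answer it in full.

\begin{thm}[Escaping boundary points]\label{thm:baker}
Let $U$ be a Baker domain of a transcendental entire function $f$. Then
$\partial U\cap I(f)$ is nonempty, and has Hausdorff dimension at least $1$.
\end{thm}

In particular, a Baker domain is never a connected component of $I(f)$: the
component that contains it always meets the Julia set.

Our method applies also to basins. The hypothesis of the next theorem holds
for the basins considered in \cite{BJR}. It also holds whenever $U$ contains
an asymptotic curve for an asymptotic value in $U$.

\begin{thm}[Unbounded basins]\label{thm:basin}
Let $U$ be an invariant attracting or parabolic Fatou component of a
transcendental entire function $f$. Suppose that there is a curve
$\gamma\subset U$ to infinity such that $f(\gamma)$ is relatively compact in
$U$. Then $\partial U\cap I(f)$ has Hausdorff dimension at least $1$.
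\end{thm}

Let us describe the proof. We find an accessible repelling periodic point
$p\in\partial U$, and pull back a curve to infinity in $U$ towards $p$. The
pullbacks are the teeth of an invariant comb. In a Cantor bouquet they would
converge to the hair at $p$. In general we know nothing about the topology of
their limit set, and $f$ may behave wildly in the gaps between the teeth.

The main new observation concerns orbits in the limit set that return to a
bounded region at a late time. Such a return closes off the nearby gaps by
crosscuts on which the iterates are bounded. Since $f$ has no poles, a
preimage of a curve to infinity cannot be trapped behind such a crosscut. This
forces the iterates to omit values near the limit set, and a winding number
argument then bounds their valence. An area estimate finally shows that almost
every point of the limit set escapes, for harmonic measure seen \emph{from the
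comb} rather than from $U$. This last step follows the strategy used by Rippon
and Stallard \cite{RS2} in the univalent case.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects background on absorbing domains and on lifts
of curves. The periodic point is found in Section~\ref{sec:periodic}, and the
comb is built in Section~\ref{sec:comb}. Section~\ref{sec:returns} studies
late returns, and Section~\ref{sec:valence} contains the bound on the valence.
Both theorems are deduced in Section~\ref{sec:proof}.

\subsection*{Basic notation}
Throughout, $f$ is a transcendental entire function, and $D(z,r)$ is the open
disk of radius $r$ around $z$. We write $\zeta=x+iy$.

\section{Absorbing domains and lifts of curves}\label{sec:prelim}

Since $F(f^n)=F(f)$ and $I(f^n)=I(f)$, we may replace $f$ by an iterate
whenever convenient. Periodic Fatou components are simply connected
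\cite{Ba}. If $g$ is entire and nonconstant, $U$ is a simply connected domain
and $\Ut$ is a component of $g^{-1}(U)$, then $\Ut$ is simply connected.
Moreover, $g(\Ut)$ is dense in $U$, by Iversen's theorem \cite[Chapter XI]{N}.

\begin{thm}[{Cowen \cite{C}}]\label{thm:cowen}
Let $U$ be an invariant Baker domain of $f$. Then there are a domain
$V\subset U$ with $f(V)\subset V$, a domain $S$ which is the plane, a
horizontal half-plane or a horizontal strip, and a holomorphic map $a:U\to S$
with the following properties:
\begin{enumerate}
\item $a\circ f=a+1$, and $a$ is injective on $V$;
\item if $K\subset U$ is compact, then $f^n(K)\subset V$ for large $n$;
\item if $K\subset S$ is compact, then $K+n\subset a(V)$ for large $n$.
\end{enumerate}
\end{thm}

Let $g$ be holomorphic and nonconstant on a domain $G$. A path can be lifted
under $g$, from any preimage of its initial point, for as long as the lift
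remains in a compact subset of $G$. The lift is unique if the path avoids the
critical values.

We control lifts by the length--area method, as in the Gross star theorem
\cite[Chapter XI]{N}. Given a conformal metric $\rho$ and a Borel set
$X\subset G$, put
\begin{equation}\label{eq:h}
 h(z):=\sum_{w\in X,\ g(w)=z}\frac{\rho(w)^2}{|g'(w)|^2},
 \qquad\text{so that}\qquad \int_\C h=\int_X\rho^2 .
\end{equation}
Let $\beta:[0,1]\to\C$ be a smooth path avoiding the critical values. Let
$\tilde\beta_j\subset X$ be lifts of subpaths of $\beta$, no two of which
agree at any time. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cs}
 \sum_j\len_\rho(\tilde\beta_j)^2\leq\max|\beta'|^2\int_0^1h(\beta(t))\,dt .
\end{equation}
Besides the Euclidean metric, we use the metric
\[ \rho_*(z):=\frac1{(2+|z|)\log(2+|z|)}, \]
which is complete and has finite area on $\C$.

By a \emph{family of curves} we mean a smooth map $\beta:J\times I\to\C$ with
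nonvanishing Jacobian, where $J$ and $I$ are nondegenerate intervals and $I$
is compact. We write $\beta_v:=\beta(\cdot,v)$.

\begin{lem}[Lifts of families]\label{lem:lifts}
Let $\beta$ be a family of curves.
\begin{enumerate}
\item If $J$ is compact, then there is a constant $C$, depending only on
$\beta$, with the following property. For all $g$ and $X$ there is $v\in I$
such that $\beta_v$ avoids the critical values of $g$, and every lift in $X$
of a subpath of $\beta_v$ has Euclidean length at most $C\sqrt{\area X}$.
\item If $g$ is entire, then for almost every $v$, every lift of a subpath of
$\beta_v$ extends to a lift of all of $\beta_v$.
\end{enumerate}
\end{lem}
\begin{proof}
Only countably many $\beta_v$ contain a critical value. On a compact
rectangle, $\beta$ has bounded multiplicity and its Jacobian is bounded away
from zero. So the integral of $h\circ\beta$ over this rectangle is at most a
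constant times $\int_X\rho^2$. For $\rho=1$, claim (1) now follows from
\eqref{eq:cs}. For $\rho=\rho_*$ and $X=\C$ we see that, for almost every $v$,
lifts over bounded time intervals have finite $\rho_*$-length. Such lifts are
bounded, which gives (2).
\end{proof}

\section{Accessible periodic points}\label{sec:periodic}

Our construction begins at a periodic point of $\partial U$. For basins of
rational maps, such points were found by Przytycki and Zdunik \cite{PZ} using
geometric coding trees and Pesin theory; see also \cite[Chapter 11]{PU}.
Transcendental versions, with hypotheses on the singular values, are given in
\cite{JF,J}. We need just one point, but without such hypotheses. We follow
the method of \cite{PZ}, after pruning the tree so that it becomes bounded.

\begin{prop}[Periodic accesses]\label{prop:periodic}
Let $U$ be an invariant Fatou component on which $f$ is not injective. Then
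there are $n\geq1$, a repelling fixed point $p$ of $f^n$, and a curve
$\alpha\subset U$ tending to $p$, such that the branch of $f^{-n}$ fixing $p$
maps $\alpha$ into itself.
\end{prop}
\begin{proof}
\emph{A tree with short edges.} Choose $z_*\in U$ with distinct noncritical
preimages $z^0,z^1\in U$, and smooth paths $\gamma^i:[0,1]\to U$ from $z_*$ to
$z^i$. For $t$ in a small disk $D_0$ around $0$, the preimage of $z_*+t$ near
$z^i$ has the form $z^i+tk_i(t)$, with $k_i$ holomorphic and zero-free. Put
\[ \gamma^i_t(s):=\gamma^i(s)+t\,k_i(t)^s . \]
If $D_0$ is small, then these paths lie in $U$, and the maps
$t\mapsto\gamma_t^i(s)$ are univalent, with derivatives uniformly bounded away
from zero. Let $h_n$ be the function \eqref{eq:h} for $g=f^n$, $X=\C$ and
$\rho=\rho_*$. The integral over $D_0$ of
\[ S_n(t):=h_n(z_*+t)+\sum_{i=0}^1\int_0^1h_{n-1}(\gamma_t^i(s))\,ds \]
is bounded independently of $n$. Hence $\sum n^{-2}S_n(t)<\infty$ for almost
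every $t$. Also, for almost every $t$, both paths avoid the critical values of
all iterates. We fix such a $t$, and from now on write $z_*$ and $\gamma^i$
for $z_*+t$ and $\gamma^i_t$.

Set $z(\emptyset):=z_*$. For a word $w=w_1\dots w_n\in\{0,1\}^n$, let $e(w)$
be the lift of $\gamma^{w_n}$ under $f^{n-1}$ that starts at
$z(w_1\dots w_{n-1})$, and let $z(w)$ be its endpoint. These lifts exist by
\eqref{eq:cs} and the completeness of $\rho_*$. By induction, different words
of length $n$ give different points $z(w)\in f^{-n}(z_*)$, and
$f(e(w_1\dots w_n))=e(w_2\dots w_n)$ for $n\geq2$. Thus
\[ \sum_{|w|=n}\left(\len_{\rho_*}(e(w))^2+
   \frac{\rho_*(z(w))^2}{|(f^n)'(z(w))|^2}\right)=O(n^2). \]

\emph{Pruning.} Let $\theta:=\sqrt{2/3}$. Call a word of length $n$ \emph{bad}
if its term in this sum exceeds $\theta^{2n}$. The number $b_n$ of such words
is $O(n^2(3/2)^n)$. So we can choose $n_0$ with
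$\sum_{j\geq n_0}b_j(7/4)^{1-j}\leq1/4$. We now use a standard count of
Golod--Shafarevich type; compare \cite{Mi}. Let $a_n$ be the number of words
of length $n$ that have no bad subword of length at least $n_0$. Then
\[ a_{n+1}\geq2a_n-\sum_{j=n_0}^{n+1}b_j\,a_{n+1-j}, \]
and hence $a_{n+1}\geq\frac74a_n$ by induction. Therefore the set
$Y\subset\{0,1\}^\Z$ of sequences without such subwords is nonempty. It is
compact and invariant under the shift $\sigma$.

For $\omega\in Y$, the edges $e(\omega_1\dots\omega_n)$ form a path in $U$,
the \emph{branch} of $\omega$. The branches have uniformly bounded
$\rho_*$-length, so they lie in a bounded set. The part of a branch beyond
$z(\omega_1\dots\omega_n)$, which we call its \emph{$n$-th tail}, has
Euclidean length $O(\theta^n)$. So the branch converges to a point
$\pi(\omega)$, where $\pi$ is continuous and $f\circ\pi=\pi\circ\sigma$.

\emph{Expansion.} Let $\mu$ be an ergodic invariant probability measure on
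$Y$. For $M>0$, the function $\varphi_M:=\max(\log|f'|,-M)$ is Lipschitz on
bounded sets. The point $f^j(z(\omega_1\dots\omega_n))$ is within
$O(\theta^{n-j})$ of $\pi(\sigma^j\omega)$, and $\omega_1\dots\omega_n$ is not
bad for $n\geq n_0$. Hence
\[ \sum_{j=0}^{n-1}\varphi_M(\pi(\sigma^j\omega))\geq n\log(1/\theta)-O(1). \]
Integrating, and letting first $n$ and then $M$ tend to infinity, we obtain
\[ \chi:=\int\log|f'\circ\pi|\,d\mu\geq\log(1/\theta)>0 . \]

By the theorems of Birkhoff and Poincar\'e, there is $\omega\in Y$, recurrent
under $\sigma^{-1}$, such that $x_n:=\pi(\sigma^{-n}\omega)$ and
$d_n:=|(f^n)'(x_n)|$ satisfy $\frac1n\log d_n\to\chi$. In particular,
$|f'(x_n)|=e^{o(n)}$. Since the $x_n$ are bounded, there is $c>0$ such that
the branch of $f^{-1}$ taking $x_{n-1}$ to $x_n$ is defined on
$D(x_{n-1},2c|f'(x_n)|^2)$. On the disk of half this radius, Koebe's theorem
bounds its derivative at $z$ by
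\[ |f'(x_n)|^{-1}\exp\bigl(C|z-x_{n-1}|\,|f'(x_n)|^{-2}\bigr). \]
The series $\sum d_{n-1}^{-1}|f'(x_n)|^{-2}$ converges. So, if $r$ is small,
induction shows that the branch $g_n$ of $f^{-n}$ with $g_n(x_0)=x_n$ is
defined on $D:=D(x_0,r)$ for all $n$, and satisfies $|g_n'|\leq2/d_n$.

\emph{Closing.} Choose $k$ such that all $k$-th tails have length less than
$r/4$. Choose $n$ such that $d_n>8$ and $\omega':=\sigma^{-n}\omega$ agrees
with $\omega$ in positions $1,\dots,k$. Then $z_0:=z(\omega_1\dots\omega_k)$
is within $r/4$ of both $x_0$ and $x_n$. So $g_n$ is a contraction of $D$ into
$D(x_0,3r/4)$. Let $p$ be its fixed point.

The $(n+k)$-th tail of $\omega'$ is a lift under $f^n$ of the $k$-th tail of
$\omega$, and it ends at $x_n$. So it is the image of that tail under $g_n$.
Hence the part $\alpha_0$ of the branch of $\omega'$ between levels $k$ and
$n+k$ is a path in $U\cap D$ from $z_0$ to $g_n(z_0)$. The curve
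$\alpha:=\bigcup_{m\geq0}g_n^m(\alpha_0)$ tends to $p$. It lies in $F(f)$, and
therefore in $U$.
\end{proof}

\section{Invariant combs}\label{sec:comb}

Let $U$ be an invariant Fatou component, and let $p$ be a repelling fixed
point with multiplier $\lambda$. Its \emph{Poincar\'e function} is the entire
function $\Phi$ with
\[ \Phi(0)=p,\qquad\Phi'(0)=1,\qquad\Phi(\lambda w)=f(\Phi(w)). \]
The use of this coordinate to study accesses to $p$ is classical in polynomial
dynamics; see \cite{Po,ELe}.

\begin{defn}[Invariant comb]\label{defn:comb}
An \emph{invariant comb} for $U$ consists of
\begin{itemize}
\item a smooth simple curve $\delta\subset\Phi^{-1}(U)$ from $0$ to $\infty$
with $\lambda\delta=\delta$, called the \emph{spine};
\item simple curves $\tau_n=\lambda^{-n}\tau_0:[0,\infty)\to\Phi^{-1}(U)$,
$n\in\Z$, called the \emph{teeth};
\item a family of curves $\eta:[0,\infty)\times I\to U$, called the
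\emph{exits}.
\end{itemize}
These are required to satisfy the following conditions.
\begin{enumerate}
\item The teeth are pairwise disjoint, and each meets $\delta$ exactly in its
initial point.
\item As $t\to\infty$, we have $\Phi(\tau_0(t))\to\infty$, and
$\eta_v(t)\to\infty$ uniformly in $v$.
\item Every compact subset of $U$ is disjoint from $\Phi(\tau_n)$ for all
large positive $n$.
\item The exits are disjoint from $\Phi(\tau_n)$ for all $n\geq0$.
\end{enumerate}
\end{defn}

Note that the conditions persist if we relabel the teeth so that some $\tau_n$
with $n>0$ becomes $\tau_0$.

\begin{prop}[Existence of combs]\label{prop:combexists}
Let $U$ be a Baker domain that is not univalent, or a basin as in
Theorem~\ref{thm:basin}. Then, after passing to an iterate of $f$, there is an
invariant comb for $U$.
\end{prop}
\begin{proof}
We may assume that $U$ is invariant. In both cases $f$ is not injective on
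$U$, so Proposition~\ref{prop:periodic} applies, and we may assume that $n=1$
there. Lift the end of $\alpha$ by the branch of $\Phi^{-1}$ taking $p$ to
$0$, and let $\Ut$ be the component of $\Phi^{-1}(U)$ containing this lift.
Then $\Ut$ is simply connected, $0\notin\Ut$ and $\lambda\Ut=\Ut$. So the
quotient $\Ut/\lambda$ is an annulus.

It suffices to find teeth in $\Ut$ and exits that satisfy the conditions not
involving $\delta$. Indeed, we can then take for $\delta$ the preimage of a
smooth essential Jordan curve in $\Ut/\lambda$ through the projection of
$\tau_0(0)$. A compact arc of $\delta$ meets only finitely many teeth, by (3)
and because $\tau_n\to\infty$ uniformly as $n\to-\infty$. So $\tau_0$ has a
last point on $\delta$, and we discard the part before it.

\emph{Basins.} Let $q:=\lim f^n|_U$. We may assume that $\gamma$ is smooth and
simple and avoids $q$. Thicken it to a family $\eta$ of simple curves tending
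uniformly to infinity, whose union $P\subset U$ avoids $q$ and has relatively
compact image in $U$. By Lemma~\ref{lem:lifts}(2) and the density of
$\Phi(\Ut)$, some tail of some $\eta_v$ has a lift $\tau_0\subset\Ut$.

If $K\subset U$ is compact, then $f^n\to q$ uniformly on $K\cup P$. So, for
large $n$, the set $f^n(K\cup P)$ is disjoint from $P$, and hence
$\Phi(\tau_n)$ is disjoint from $K\cup P$. This proves (3). Passing to an
iterate, we may assume that $\Phi(\tau_n)\cap P=\emptyset$ for all $n\geq1$.
Then the teeth are pairwise disjoint, and (4) holds after relabelling.

\emph{Baker domains.} Let $a$ and $V$ be as in Theorem~\ref{thm:cowen}, and
put $A:=a\circ\Phi$ on $\Ut$, so that $A(\lambda w)=A(w)+1$. Since $f$ is not
injective on $U$, it is not injective on the dense open subset $\Phi(\Ut)$.
Hence there are $w\neq w'$ in $\Ut$ with $A(w)=A(w')$.

Multiplying both points by a high power of $\lambda$, we may assume that
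$\Phi(w),\Phi(w')\in V$, so that $\Phi(w)=\Phi(w')$. We may also assume that
$a(V)$ contains a half-strip $\{t+iv:t\geq t_0,\ v\in I_0\}$ having $A(w)$ in
its interior. Define
\[ \eta_v(t):=(a|_V)^{-1}(t_0+t+iv). \]
Since $f(\eta_v(t))=\eta_v(t+1)$, these curves tend to infinity uniformly.
Moving $w$ and $w'$ slightly, we may assume that $v_*:=\im A(w)$ is a regular
value of $\im a$ and $\im A$, and that Lemma~\ref{lem:lifts}(2) applies to
$\eta_{v_*}$ and $\Phi$. Call the components of $\{\im a=v_*\}$ and of
$\{\im A=v_*\}$ \emph{leaves}. The functions $a$ and $A$ are injective on each
of their leaves.

The function $\im A$ descends to a nonconstant harmonic function on the
annulus $\Ut/\lambda$. By the maximum principle, its level set at $v_*$ has at
most one closed component, which is essential and so lifts to a single leaf.
This leaf cannot contain both $w$ and $w'$. So we may suppose that the leaf
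through $w$ projects to a line. It is then disjoint from its images under all
nonzero powers of $\lambda$. Let $\tau_0$ be the lift of the tail of
$\eta_{v_*}$ that starts at $w$, and take as exits the curves $\eta_v$ with
$v$ in a compact interval $I\subset I_0\setminus\{v_*\}$. The teeth are
pairwise disjoint, and (2) and (4) hold.

To verify (3), let $\ell_n\subset U$ be the leaf containing $\Phi(\tau_n)$.
Then $f(\ell_{n+1})\subset\ell_n$, and $\ell_n=\ell_0$ for $n\leq0$. Suppose
that $\ell_m=\ell_n$ for some $n<m$. Then the sequence $(\ell_j)_{j\leq m}$ is
periodic, and hence constant. The points $\Phi(\tau_m(1))$ and
$\Phi(\tau_{m-1}(0))$ thus lie on one leaf and have the same image under $a$,
so they coincide. If $m$ is large, the injectivity of $\Phi$ near $0$ gives
$\tau_m(1)=\tau_{m-1}(0)$, which is impossible. So the leaves $\ell_m$ are
eventually pairwise different. A compact subset of $U$ meets only finitely
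many leaves, and (3) follows.
\end{proof}

\subsection*{Straightening the comb}
From now on we fix an invariant comb. All teeth leave $\delta$ on the same
side. The teeth $\tau_n$ and $\tau_{n+1}$, the arc of $\delta$ between them
and the point $\infty$ form a Jordan curve. The rest of the spine and the
other teeth lie on one side of this curve. We call the other side the
\emph{gap} $G_n$.

The gaps are pairwise disjoint. Their union with the teeth (without initial
points) is a simply connected domain $H\subset\C\setminus\{0\}$ with
$\lambda H=H$. The quotient $(H\cup\delta)/\lambda$ is obtained from
$\ol{G_0}$ by gluing $\tau_0$ to $\tau_1$. So it is a half-open annulus, and
$\tau_0$ tends to its open end. In the metric $|dw|/|w|$, this annulus has
finite area and its essential loops have length at least $\log|\lambda|$.
Hence its modulus $b$ is finite, and there is a conformal isomorphism
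\[ \psi:\Sigma:=\{0<\im\zeta<b\}\to H\quad\text{with}\quad
   \psi(\zeta+1)=\lambda\psi(\zeta). \]
Conjugating $f$ by $z\mapsto\bar z$ if necessary, we may assume that $\delta$
corresponds to the upper boundary line $T$ of $\Sigma$, to which $\psi$
extends continuously. Put $\Psi:=\Phi\circ\psi$. Then
\begin{equation}\label{eq:Psi}
 \Psi(\zeta+1)=f(\Psi(\zeta)),\qquad\text{and}\qquad
 \Psi(x+iy)\to p\quad\text{as }x\to-\infty,
\end{equation}
uniformly for $y$ bounded away from $0$. We keep the notation $\tau_n$ and
$G_n$ for the preimages of the teeth and gaps under $\psi$. Thus
$\tau_n=\tau_0-n$.

\begin{prop}[Boundary values]\label{prop:boundary}
As $t\to\infty$, we have $\im\tau_0(t)\to0$ and $\re\tau_0(t)\to+\infty$. For
almost every $r\in\R$, the limit $\Psi(r):=\lim_{y\to0}\Psi(r+iy)$ exists and
belongs to $\partial U\subset\C$.
\end{prop}
\begin{proof}
We have seen that $\im\tau_0\to0$. The annulus has finite area, so for almost
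every $r$ the image under $\psi$ of the vertical segment over $r$ has finite
length in $|dw|/|w|$. In particular this image is bounded, and $\Psi(r)$
exists.

Fix such an $r$. For each $k_0$, the segments over $r+k$, with $k\leq k_0$ an
integer, have uniformly bounded images. So $\tau_0$ eventually avoids all of
them. Hence either $\re\tau_0\to+\infty$, or $\tau_0$ eventually stays between
two consecutive segments. In the second case, the lower end of the segment
over $r$ meets no tooth, and so lies in one gap. This is impossible, because
$\psi(\zeta)\to\infty$ as $\im\zeta\to0$ within a gap.

It follows that the segment over $r$ meets $\tau_n$ for all large $n$, at
heights tending to zero. By Definition~\ref{defn:comb}(3), we have
$\Psi(r)\in\partial U$.
\end{proof}

Let $\Omega_m$ be the component of $\Sigma\setminus\tau_m$ adjacent to the
real axis. It consists of the gaps $G_n$ with $n\geq m$ and the teeth between
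them. We shall use the following immediate facts.
\begin{itemize}
\item Each gap has area at most $b$. Its closure is bounded on the left and
does not meet $\R$.
\item We have $\im\zeta\to0$ as $\re\zeta\to+\infty$ in $\Omega_0$.
\item Given $m$ and $x_0$, the half-strip $\{x\leq x_0,\ 0<y\leq\eps\}$ lies
in $\Omega_m$ for small $\eps$.
\item A crosscut of $\Omega_m$ from $r\in\R$ to $\tau_m$ divides $\Omega_m$
into two parts. The \emph{left part}, which is adjacent to $(-\infty,r)$, is
bounded on the right.
\end{itemize}
By \eqref{eq:Psi}, the sets $\Psi(\partial G_n\cap T)$ tend to $p$. So, after
relabelling the teeth, we may assume that \emph{the exits are disjoint from
$\Psi(\partial G_n)$ for all $n\geq0$.}

The next lemma is where the absence of poles is essential.

\begin{lem}[Lifts cannot be trapped]\label{lem:trap}
Let $\gamma$ be a crosscut of $\Omega_m$ from $\R$ to $\tau_m$, and let
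$n\geq m$. Let $\beta$ be a curve to infinity that is disjoint from
$\Psi(\partial G_n)$. Then every maximal lift of $\beta$ that starts in $G_n$,
in the left part of $\Omega_m\setminus\gamma$, meets $\gamma\cap G_n$.
\end{lem}
\begin{proof}
The lift cannot leave $G_n$. If it does not meet $\gamma$, then it stays in a
bounded part of $\ol{G_n}\cap\Psi^{-1}(\beta)$, and hence in a compact subset
of $\Sigma$. So all of $\beta$ lifts, and $\beta$ is bounded. This is a
contradiction.
\end{proof}

\section{Late returns}\label{sec:returns}

Let $R_1$ be any number such that $D(0,R_1)$ contains $p$ and all the points
$\eta_v(0)$. Our aim is to show that
\[ E:=\{r\geq0:|\Psi(r)|<R_1\} \]
has finite measure. This is trivial if $E$ is bounded, so \emph{in this
section and the next we assume that $E$ is unbounded.}

\begin{prop}[Omitted values]\label{prop:omit}
Let $K\subset U$ be compact and let $x_0\in\R$. Then there is $\eps>0$ such
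that $\Psi(x+iy)\notin K$ whenever $x\leq x_0$ and $0<y\leq\eps$.
\end{prop}
\begin{proof}
Using a Riemann map of $U$, choose a family of Jordan curves $\kappa_s$, each
surrounding $K$ and all points $\eta_v(0)$, and a closed Jordan domain
$K'\subset U$ containing them. We parametrize each $\kappa_s$ twice around, so
that all of its arcs are subpaths. Choose $t_1$ such that $|\eta_v(t)|>R_1$
for $t\geq t_1$. By Lemma~\ref{lem:lifts}(1), there is a constant $\Lambda$
with the following property: for each $n$ there are $s$ and $v$ such that all
lifts in $G_n$ of subpaths of $\kappa_s$ or of $\eta_v|_{[0,t_1]}$ have length
at most $\Lambda$.

Pick $r\in E$ with $r>x_0+2\Lambda$. Take $m\geq0$ so large that
$\Psi(\partial G_n)\cap K'=\emptyset$ for $n\geq m$, and that $|\Psi|<R_1$ on
the vertical crosscut $\gamma$ of $\Omega_m$ that starts at $r$. For small
$\eps$, the half-strip $\{x\leq x_0,\ 0<y\leq\eps\}$ lies in the left part of
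$\Omega_m\setminus\gamma$.

Suppose that $\Psi(\zeta)\in K$ for some $\zeta$ in this half-strip. Then
$\zeta\in G_n$ for some $n\geq m$; let $s$ and $v$ be as above. Moving
vertically down from $\zeta$ to $\partial G_n$, we pass a point
$\zeta'\in G_n$ with $\Psi(\zeta')\in\kappa_s$. Let $\beta$ run from
$\Psi(\zeta')$ along $\kappa_s$ to $\eta_v$, and then along $\eta_v$ to
infinity. Consider the lift of $\beta$ from $\zeta'$. Its part over $\kappa_s$
and $\eta_v|_{[0,t_1]}$ has length at most $2\Lambda$, so it does not reach
$\gamma$. On the remaining part we have $|\Psi|>R_1$, so this does not meet
$\gamma$ either. This contradicts Lemma~\ref{lem:trap}.
\end{proof}

We now come to the main step, in which the crosscut is produced by the
dynamics. Fix $v_0\in I$. For $R\geq R_1$, let $\eta^R$ be the maximal initial
piece of $\eta_{v_0}$ that lies in $D(0,R)$.

\begin{prop}[Late returns are small]\label{prop:small}
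For every $R\geq R_1$ there is $x_R>0$ with the following property. For every
$x_1\geq x_R$ there is $\eps>0$ such that each component $W$ of
$\{\zeta\in\Sigma:|\Psi(\zeta)|<R\}$ that meets
$\{x_R\leq x\leq x_1,\ 0<y\leq\eps\}$ satisfies:
\begin{enumerate}
\item $W$ has diameter less than $1$ and lies in $\Omega_0\cap\{y<b/2\}$;
\item $\Psi(W)\cap\eta^R=\emptyset$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $M\geq R+1$ be a bound for $|f|$ on $\ol{D(0,R+1)}$, and choose $t_1$ such
that $|\eta_v(t)|>M$ for $t\geq t_1$. The area of
\[ X_r:=\Omega_0\cap\{|x-r|<2\} \]
tends to zero as $r\to+\infty$. Using Lemma~\ref{lem:lifts}(1), we can
therefore choose $x_R$ such that the following hold for every $r\geq x_R$.
\begin{itemize}
\item We have $y<b/2$ on $X_r$, and $|\Psi|>R+1$ on $\tau_0\cap\{x\geq r-2\}$.
\item There are $s\in[R,R+1]$ and $v\in I$ such that the circle $\{|z|=s\}$
contains no critical value of $\Psi$, and all lifts in $X_r$ of arcs of this
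circle (of at most one turn), or of subpaths of $\eta_v|_{[0,t_1]}$, have
length less than $1/100$.
\end{itemize}

Let $x_1\geq x_R$, and apply Proposition~\ref{prop:omit} to
$K:=\eta([0,t_1]\times I)$. The points of $\Psi^{-1}(K)$ with
$x_R-1\leq x\leq x_1+1$ are bounded away from $\R$. Hence there is $n_1\geq0$
such that none of them lies in $\Omega_{n_1}$. Choose $\eps$ such that
\begin{equation}\label{eq:eps}
 \{x\leq x_1+1,\ 0<y\leq\eps\}\subset\Omega_{n_1}.
\end{equation}

Let $\zeta\in W$ satisfy $r:=\re\zeta\in[x_R,x_1]$ and $\im\zeta\leq\eps$, and
take $s$ and $v$ as above. Let $B$ be the component of
\[ \{\zeta'\in\Sigma:|\Psi(\zeta')|\leq s,\ |\re\zeta'-r|\leq1/4\} \]
that contains $\zeta$. It is path-connected and closed in $\Sigma$. It does
not meet $\tau_0$, so $B\subset X_r$.

\smallskip
\emph{Claim. The set $\Psi(B)$ does not meet $\eta_v$.}

Otherwise there is a path $C\subset B$ from $\zeta$ to a point $\zeta'$ with
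$\Psi(\zeta')\in\eta_v([0,t_1])$. Then $\zeta'\in G_n$ for some $n$ with
$0\leq n<n_1$. Let $\hat C$ be the vertical segment from $r$ to $\zeta$,
without the point $r$, followed by $C$. Let $m$ be the largest integer with
$\hat C\subset\Omega_m$. Then $0\leq m\leq n$, and $\hat C$ meets
$\tau_{m+1}$. Hence $\hat C+1$ meets $\tau_m$, and so it contains a crosscut
$\gamma$ of $\Omega_m$ from $r+1$ to $\tau_m$.

Real parts are at most $r+1/4$ on $\hat C$, and at least $r+3/4$ on $\gamma$.
So $\hat C$ is disjoint from $\gamma$. As it starts at $r$, it lies in the
left part of $\Omega_m\setminus\gamma$. By \eqref{eq:eps}, the vertical piece
of $\hat C+1$ does not meet $G_n$. Thus $\gamma\cap G_n\subset C+1$, and
\eqref{eq:Psi} gives
\[ |\Psi|\leq M\quad\text{on }\gamma\cap G_n . \]
Now lift the remainder of $\eta_v$, starting at $\zeta'$. Up to time $t_1$,
the lift has length less than $1/100$, so it does not reach $\gamma$. After
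time $t_1$ we have $|\Psi|>M$. So the lift never meets $\gamma\cap G_n$,
contrary to Lemma~\ref{lem:trap}. This proves the claim.

\smallskip
Let $\zeta_1$ be the highest point of $B$ with real part $r$. Then
$|\Psi(\zeta_1)|=s$. Follow the level curve $\Gamma$ of $|\Psi|$ from
$\zeta_1$, in either direction. As long as its image has made at most one
turn, it has length less than $1/100$ and stays in $B$. The circle meets
$\eta_v$, so by the claim a full turn is never completed. Hence both ends of
$\Gamma$ converge to points of $\R$, and $\Gamma\subset B$ cuts off from
$\Sigma$ a bounded domain $\Delta$ of diameter at most $1/50$.

The vertical segment from $\zeta_1$ to $T$ does not meet $\Gamma$ again. So it
lies outside $\Delta$, and on its initial part we have $|\Psi|>s$. Hence
$|\Psi|>s$ immediately outside $\Delta$ along all of $\Gamma$. Since $B$ is
connected, $B\subset\Delta\cup\Gamma$. Therefore $W\subset\Delta$, and then
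$W\subset B$. This proves (1).

Finally, suppose that $\Psi(W)$ meets $\eta^R$. Join such a value to
$\eta_v(0)$ by a path in $D(0,R)$, going back along $\eta^R$ and then through
the initial points of the exits. A lift of this path that starts in $W$ stays
in $W$ and in a single gap, and hence in a compact subset of $\Sigma$. So the
whole path lifts, and $\eta_v(0)\in\Psi(B)$. This contradicts the claim.
\end{proof}

\section{Bounded valence}\label{sec:valence}

Put $R:=R_1+2$ and $\Ann:=\{R_1<|z|<R_1+1\}$. For each $r\in E$ with $r>x_R$,
consider the component of $\{|\Psi|<R\}$ that contains the lower end of the
vertical segment over $r$. Let $\W$ be the union of these components. Each of
them satisfies conclusions (1) and (2) of Proposition~\ref{prop:small}.

We first record a consequence of the fact that $p$ and $\infty$ are
accessible from $U$.

\begin{lem}\label{lem:arg}
A continuous branch of $\arg(z-p)$ on $U$ is bounded on $U\cap\Ann$.
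\end{lem}
\begin{proof}
There is a locally polygonal crosscut $L$ of $U$ from $p$ to $\infty$. On
$\C\setminus\ol L$ there is a branch of $\arg(z-p)$, and it is bounded on
$\Ann\setminus L$. The two branches differ by a constant on each of the two
components of $U\setminus L$.
\end{proof}

\begin{prop}[Bounded valence]\label{prop:valence}
There is $N_*$ such that every $z\in\Ann$ has at most $N_*$ preimages under
$\Psi$ in $\W$.
\end{prop}
\begin{proof}
Let $\eps_0<b/2$ be such that Proposition~\ref{prop:omit} holds for
$K=\ol{\eta^R}$ and $x_0=x_R$, and Proposition~\ref{prop:small} holds for
$x_1=x_R$. On the half-line
\[ L_0:=\{x+i\eps_0:x\leq x_R\}, \]
the function $|\Psi|^2$ is real-analytic, and it tends to $|p|^2<R_1^2$ at
infinity. So there is $N_0$ such that $|\Psi|$ takes each value $s\geq R_1$ at
most $N_0$ times on $L_0$.

Suppose that $z\in\Ann$ has distinct preimages $\zeta_1,\dots,\zeta_N\in\W$,
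where $N\geq1$. Having at least $N$ preimages in $\W$ is an open condition, so
we may move $z$ slightly when needed.

\emph{Reduction to $z\in U$.} Suppose that $z\notin\ol U$. Join $z$ to $U$ by
a path in $\Ann$ that avoids the critical values of $\Psi$, and stop at its
first point in $\ol U$. Since the teeth are mapped into $U$, the lift from
$\zeta_j$ stays in a single gap. It also stays in its component of $\W$, and
hence in a compact subset of $\Sigma$. So the endpoint of the path has at
least $N$ preimages in $\W$. We may thus assume that $z\in U$, and that the
circle through $z$ centered at $0$ contains no critical value.

\emph{A loop.} Let $c$ be an arc of this circle from $z$ to a point
$z'\in\eta^R$, and let $\kappa$ be a path in $U$ from $z'$ to $z$. By
Lemma~\ref{lem:arg}, the winding number of the loop $c\kappa$ around $p$ is
bounded in modulus by a constant $N_1$ independent of $z$. Choose $R'\geq R$
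such that the loop lies in $D(0,R')$, and choose
\[ x_1>5+\max(x_R,x_{R'},\re\zeta_1,\dots,\re\zeta_N). \]
Now take $\eps<\eps_0$ so small that the following hold.
\begin{itemize}
\item $\Psi$ omits $\kappa$ on $\{x\leq x_1,\ 0<y\leq\eps\}$.
\item Proposition~\ref{prop:small} applies, with this $x_1$, to both $R$ and
$R'$.
\item Each $\zeta_j$ lies above the line $\{y=\eps\}$, and is connected within
$\{|\Psi|<R,\ y\geq\eps\}$ to a point $r_j+i\eps$ with $x_R<r_j<x_1-4$.
\end{itemize}
The last condition can be met by the definition of $\W$. By Sard's theorem, we
may also assume that the line $\{y=\eps\}$ is transverse to $\Psi^{-1}(c)$.

Consider the components of $\{|\Psi|<R',\ y\geq\eps\}$ that meet
$[x_1-4,x_1]+i\eps$. For each, take the convex hull of its intersection with
the line $\{y=\eps\}$. These hulls are open intervals of length less than $1$.
Any two are nested or disjoint, because the components are disjoint
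path-connected subsets of a half-plane. So they cannot cover
$[x_1-3,x_1-2]+i\eps$. Let $\xi$ be a point of this segment that is not
covered, and put
\[ L:=\{x+i\eps:x\leq\re\xi\}. \]

The path $\Psi|_L$ runs from $p$ to $\Psi(\xi)$, where $|\Psi(\xi)|\geq R'$,
and it avoids $\kappa$. So its algebraic intersection number with $c$ is, up
to sign, the winding number of $c\kappa$ around $p$. Orient the lifts of $c$
from $z$ towards $z'$, and let $u$ and $d$ be the numbers of points at which
they cross $L$ upwards and downwards, respectively. Since $\Psi$ preserves
orientation, we have shown that
\begin{equation}\label{eq:crossings}
 |d-u|\leq N_1 .
\end{equation}

\emph{Counting lifts.} Let $Q$ be the union of the half-strip
$\{x\leq x_R,\ \eps\leq y\leq\eps_0\}$ with those components of
$\{|\Psi|<R,\ y\geq\eps\}$ that meet the right side of this half-strip or
$L\cap\{x\geq x_R\}$. These components have diameter less than $1$. By the
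choice of $\xi$, the set $Q$ meets the line $\{y=\eps\}$ only in $L$.
Furthermore, $Q$ contains the points $\zeta_j$ and all the crossings above,
$\Psi$ omits $z'$ on $Q$, and $Q\cap\Psi^{-1}(c)$ is relatively compact in
$\Sigma$.

Starting at each $\zeta_j$ and at each upward crossing of $L$, follow the lift
of $c$. It cannot leave $Q$ without meeting $L_0$ or crossing $L$ downwards.
It must leave $Q$, as otherwise it would reach a preimage of $z'$ in $Q$. We
stop it when it first meets $L_0$ or crosses $L$ downwards. The $N+u$ arcs so
obtained are pairwise disjoint, and hence $N+u\leq N_0+d$. By
\eqref{eq:crossings}, we conclude that $N\leq N_0+N_1$.
\end{proof}

\section{Proof of Theorems \ref{thm:baker} and \ref{thm:basin}}
\label{sec:proof}

We now drop the assumption that $E$ is unbounded, and collect the preceding
results in a single statement.

\begin{thm}[The limit set of a comb escapes]\label{thm:comb}
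Let $U$ be an invariant Fatou component with an invariant comb. Then
$\Psi(r)\in\partial U\cap I(f)$ for almost every $r\in\R$.
\end{thm}
\begin{proof}
We first show that $E$ has finite measure, for every sufficiently large $R_1$.
If $E$ is bounded there is nothing to prove, so we may use
Proposition~\ref{prop:valence}. Let $r\in E$ with $r>x_R$. The vertical
segment over $r$ starts in a component of $\W$, and leaves this component at
height at most $b/2$. So it has a subsegment in
$\W':=\W\cap\Psi^{-1}(\Ann)$ whose image crosses $\Ann$, and hence has length
at least $1$. By the Cauchy--Schwarz inequality, the integral of $|\Psi'|^2$
over this subsegment is at least $1/b$. Integrating over $r$, we get
\[ \frac{|E\cap(x_R,\infty)|}{b}\leq\int_{\W'}|\Psi'|^2
   \leq N_*\area(\Ann)<\infty . \]

By the Borel--Cantelli lemma, almost every $r$ satisfies $r+k\in E$ for only
finitely many integers $k$. Letting $R_1$ tend to infinity through the
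integers, we obtain
\[ f^k(\Psi(r))=\Psi(r+k)\to\infty \]
for almost every $r$. By Proposition~\ref{prop:boundary}, we also have
$\Psi(r)\in\partial U$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:baker} and \ref{thm:basin}]
By Makarov's theorem \cite{M}, a Borel set of positive harmonic measure in the
boundary of a simply connected domain has Hausdorff dimension at least $1$.
For a univalent Baker domain, the result therefore follows from
Theorem~\ref{thm:known}(1).

In all other cases, Proposition~\ref{prop:combexists} provides an invariant
comb for an iterate of $f$. By Theorem~\ref{thm:comb}, the set
$\partial H\cap\Phi^{-1}(\partial U\cap I(f))$ has positive harmonic measure
with respect to $H$, and so it has dimension at least $1$. Since $\Phi$ is
locally conformal outside a discrete set, the same is true of
$\partial U\cap I(f)$.
\end{proof}

\begin{remark}
Our Baker domains are periodic by definition. The points we find need not be
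accessible from $U$, and for this reason the proof does not decide whether
every strictly preperiodic preimage component of $U$ has an escaping boundary
point. Nor do we claim that $\partial U\cap I(f)$ always contains an unbounded
connected set, as it does for a Cantor bouquet.
\end{remark}

\end{document}
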